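\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Bounded diagonal orbits outside homogeneous subsets]{Bounded diagonal orbits outside homogeneous subsets over function fields}
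\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37B05; Secondary 37A17, 11H46, 11J61}
\keywords{topological rigidity, diagonal group, function field}

\begin{abstract}
Let $\F$ be any finite field and $n\ge 3$. We construct relatively compact orbits of the diagonal group $D$ on $\SL_n\big(\F(\!(t^{-1})\!)\big)/\SL_n(\F[t])$ that meet no closed orbit of any proper closed subgroup containing a cocompact subgroup of $D$. Their union has Hausdorff dimension at least $n-1+2/n$. For $n=3$ and infinitely many fields of characteristic $2$, we also give explicit relatively compact orbits whose closures meet no compact orbit of such a subgroup.
\end{abstract}

\maketitle

\section{Introduction}\label{sec;introduction}

Higher rank diagonal groups are expected to have very few bounded orbits on the space of lattices, where bounded means relatively compact. The precise expectation goes back to Cassels and Swinnerton-Dyer \cite{CSD} and to Margulis \cite{Margulis}.

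\begin{conj}\label{conj}
For $n\ge 3$, every bounded orbit of the diagonal group on $\SL_n(\R)/\SL_n(\Z)$ is compact.
\end{conj}

Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that the union of these bounded orbits has Hausdorff dimension $n-1$, the dimension of a single orbit. This paper concerns the same problem in positive characteristic.

Let $\F$ be a field of characteristic $p$ with $q$ elements. Let $k=\F(t)$ and $\K=\F(\!(t^{-1})\!)$, with the absolute value normalized by $|t|=q$. For $n\ge3$ put
\[
G=\SL_n(\K),\qquad \Gamma=\SL_n(\F[t]),\qquad X=G/\Gamma,
\]
and let $D$ be the diagonal subgroup of $G$. Hausdorff dimension on $X$ is computed locally from the maximum norm on matrices.

Huang and Shi \cite{HS} found a bounded non-closed $D$-orbit for $n=4$ and $p=3,5,7,11$. They used the counterexamples to the $t$-adic Littlewood conjecture in \cite{ANL,GR}; Lai and Sprang \cite{LS} have since found counterexamples in every odd characteristic. The orbit in \cite{HS} is built inside a closed orbit of a block diagonal subgroup.

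One may hope to repair Conjecture \ref{conj} over $\K$ by allowing more groups than $D$. We say that a closed subgroup $H\le G$ has \emph{full rank} if $D/(D\cap H)$ is compact. Examples are the closed subgroups containing $D$, and the groups $\SL_n(R)$ for infinite closed subfields $R\subset\K$. These are the groups that occur in measure rigidity: by Einsiedler, Lindenstrauss and Mohammadi \cite[Theorem 1.1]{ELM}, every $D$-invariant ergodic probability measure of positive entropy is the $D$-average of the invariant measure on a closed orbit of a full rank subgroup.

A very weak form of rigidity would thus say that every point with bounded $D$-orbit lies on a closed orbit of some proper full rank subgroup. Let
\[
\cE=\left\{x\in X:
\begin{array}{l}
Dx \text{ is bounded, and } Hx \text{ is non-closed}\\
\text{for every full rank subgroup } H\neq G
\end{array}\right\}
\]
be the set of exceptions. It is $D$-invariant. Our main result is that this weak form always fails, even if one discards a set of dimension $n-1$.

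\begin{thm}\label{thm;main}
Let $\F$ be any finite field and let $n\ge3$. The intersection of $\cE$ with any nonempty open subset of $X$ has Hausdorff dimension at least $n-1+2/n$. Moreover, there is $x\in\cE$ such that $\overline{Dx}\cap\cE$ contains uncountably many $D$-orbits.
\end{thm}

The single case $H=D$ of the definition of $\cE$ is the conclusion of the theorem of Huang and Shi.

One may next ask whether the closure of a bounded orbit must at least meet a compact orbit of a full rank subgroup. For $g\in\GL_n(\K)$ put
\[
[g]=\diag(1,\dots,1,\det g^{-1})\,g\,\Gamma\in X,\qquad
\fm(g)=\inf_{0\ne v\in\F[t]^n}\frac{\prod_i|(gv)_i|}{|\det g|}.
\]
By Mahler's criterion, $D[g]$ is bounded if and only if $\fm(g)>0$. One always has $\fm(g)\le q^{1-n}$, because the box $\{|\xi_1|\le1,\ |\xi_2|,\dots,|\xi_n|\le q^{-1}\}$ has $q$ times the covolume of $\F[t]^n$. See Guo, Liu and Shi \cite{GLS} for a study of the largest value of $\fm$.

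\begin{thm}\label{thm;two}
Let $p=2$ and $n=3$, and let $\beta=1+t^{-1}+\cdots\in\K$ satisfy $\beta^3=1+t^{-1}$. Suppose that all minors of $M\in\GL_3(\F)$ are nonzero, and put $g_M=M\diag(1,\beta,\beta^2)$.
\begin{enumerate}
\item We have $\fm(g_M)=q^{-2}$, the largest possible value.
\item If the entries of $M$ lie in a subfield with $2^e$ elements, where $\gcd(e,6)=1$, then the compact set $\overline{D[g_M]}$ meets no compact orbit of any full rank subgroup.
\end{enumerate}
\end{thm}

Cauchy matrices provide examples for (2) whenever $\log_2q$ has a prime factor larger than $3$.

To prove Theorem \ref{thm;main} we use a division algebra over a subfield of $k$ to obtain two families of bounded orbits through one compact orbit. We then glue half of an orbit from the first family to half of an orbit from the second. A cross ratio shows that no proper subfield of $\K$ accounts for both halves. The boundedness in Theorem \ref{thm;two} has a different source, a halving recursion for a Pad\'e approximation problem.

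Several ingredients have pr\'ecursors. The groups $\SL_n(R)$ are pointed out in \cite{ELM}, and anisotropic forms over a subfield were used to obtain bounded orbits in characteristic zero; see Hines \cite{Hines}. Wang and Wei \cite{WW} mix two coordinates of a lattice, as we do, to find bounded orbits with inhomogeneous closures for diagonal subgroups of $\SL_n(\R)$ of rank at most $n-2$. They also treat the full diagonal group of $\Sp_{2m}(\R)$. Lemma \ref{lem;structure} is an elementary statement in the spirit of Pink \cite{Pink}, and Lemma \ref{lem;pade} is related to Mahler's perfect systems \cite{Mahler}.

We do not know whether the bound in Theorem \ref{thm;main} is sharp. Nor do we know whether $\cE$ contains a nonempty compact $D$-invariant set, which would combine the two phenomena above.

\section{Closed Orbits of Full Rank Subgroups}\label{sec;closed}

This section shows that, for suitable $x$, a full rank subgroup with a closed orbit through $x$ comes from a subfield of $\K$. Let $E_{ij}$ be the matrix units and $u_{ij}(\xi)=I+\xi E_{ij}$. Let $a_i\in D$ have $i$th diagonal entry $t^{n-1}$ and all other diagonal entries $t^{-1}$. Given $x=g\Gamma$ with $g\in G$, and a subgroup $H$, we write
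\[
\Delta_H=\Gamma\cap g^{-1}Hg.
\]
If $H$ has full rank, then $D=C(D\cap H)$ for a compact set $C\subset D$. If $Hx$ is closed, then the orbit map $H\to Hx$ is open, so every open subgroup of $H$ also has a closed orbit through $x$.

\begin{lem}\label{lem;closing}
Suppose $H$ has full rank and $Hg\Gamma$ is closed. If $d_j\in D$ and $\gamma_j\in\Gamma$ are such that $\{d_jg\gamma_j\}_{j\ge0}$ is bounded in $G$, then the $\gamma_j$ lie in finitely many right cosets of $\Delta_H$. In particular, if $\gamma_j=\gamma^j$, then $\gamma^N\in\Delta_H$ for some $N\ge1$.
\end{lem}

\begin{proof}
The $\Gamma$-orbit of $Hg$ in $H\backslash G$ is closed and countable, so it is discrete by the Baire category theorem. The points $Hg\gamma_j=Hd_j^{-1}(d_jg\gamma_j)$ stay in a compact set. Hence there are finitely many of them.
\end{proof}

\begin{de}
A point $x=g\Gamma$ is \emph{irreducible} if $\Delta_H$ spans $M_n(k)$ over $k$ for every full rank subgroup $H$ such that $Hx$ is closed.
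\end{de}

We will check irreducibility with the following observation.

\begin{lem}\label{lem;maximal}
Let $L\subset M_n(k)$ be a field extension of $k$ of degree $n$ with no proper intermediate field. The only $k$-subalgebra properly containing $L$ is $M_n(k)$.
\end{lem}

\begin{proof}
Such an algebra acts irreducibly on $k^n$. Since $L$ is its own commutant, the commutant of the algebra is a proper subfield of $L$ containing $k$. Thus it is $k$, and the Jacobson density theorem applies.
\end{proof}

\begin{lem}\label{lem;structure}
Suppose $x$ is irreducible, $H$ has full rank and $Hx$ is closed. Then there are an infinite closed subfield $R\subset\K$ and a diagonal matrix $c\in\GL_n(\K)$ such that
\[
\SL_n(R)\subset cHc^{-1}\subset\K^*\GL_n(R).
\]
Consequently $ch^nc^{-1}\in\SL_n(R)$ for all $h\in H$.
\end{lem}

\begin{proof}
For $i\ne j$ let $V_{ij}=\{\xi\in\K:u_{ij}(\xi)\in H\}$, a closed additive subgroup of $\K$. The group $D/(D\cap H)$ is profinite. Hence for every $a\in D$ there are $\sigma_m\in D\cap H$ with $\sigma_ma^{-m!}\to I$. We say that such a sequence \emph{follows} $a$.

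\emph{Step 1: a way to produce elements of $V_{ij}$.} Let $h_m\in H$ tend to $I$. Let $\sigma_m\in D\cap H$ and $r_m\ge0$ be such that $\{\sigma_ma_i^{-r_m}\}$ is bounded. Suppose that for each $l\ne i$ the $(i,l)$ entry of $\sigma_mh_m\sigma_m^{-1}$ converges to some $\xi_l$. We claim that $\xi_j\in V_{ij}$ for all $j\neq i$.

The other entries of $h_m-I$ are multiplied by bounded factors, so the limit $I+\sum_{l\ne i}\xi_lE_{il}$ lies in $H$. Let $a\in D$ have entries $t^{2-n}$ in positions $i,j$ and $t^2$ elsewhere. The conjugates of this limit by a sequence following $a$ converge to $u_{ij}(\xi_j)$, which proves the claim.

\emph{Step 2: all $V_{ij}$ are nonzero.} Since $\Delta_D$ is abelian and $x$ is irreducible, $Dx$ is not closed. So $(D\cap H)x$ is not closed, and $D\cap H$ is not open in $H$. There are therefore an index $i$ and elements $h_m\to I$ of $H$, each with a nonzero off-diagonal entry in row $i$. Choose $r_m$ so that the largest off-diagonal entry in row $i$ of $a_i^{r_m}h_ma_i^{-r_m}$ has absolute value in $(q^{-n},1]$. Applying Step 1 to a subsequence gives $V_{ij}\ne0$ for some $j$.

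Next we show that for all $h\in H$, $i\ne j$ and $i'\ne j'$,
\begin{equation}\label{eq;transport}
h_{i'i}\,(h^{-1})_{jj'}\,V_{ij}\subset V_{i'j'}.
\end{equation}
Let $\xi\in V_{ij}$. Conjugating $u_{ij}(\xi)$ by a sequence following $a_i^{-1}$, and then by $h$, gives elements
\[
h_m=I+t^{-n\cdot m!}\xi_m\,hE_{ij}h^{-1}\in H,\qquad \xi_m\to\xi.
\]
Step 1, with a sequence following $a_{i'}$, now gives \eqref{eq;transport}.

Let $H^0$ be the irreducible component of $H$ containing $I$, for the Zariski topology. It is a closed subgroup of finite index, so it has full rank and $H^0x$ is closed. As $x$ is irreducible, $H^0$ spans $M_n(\K)$. Hence neither $h_{i'i}$ nor $(h^{-1})_{jj'}$ vanishes identically on $H^0$, and neither does their product. By \eqref{eq;transport}, all $V_{i'j'}$ are nonzero.

\emph{Step 3: the field $R$.} The closed ring $R_{ij}=\{\xi:\xi V_{ij}\subset V_{ij}\}$ contains $d_{ii}/d_{jj}$ for all $d\in D\cap H$. So it contains a field $\F_p(\!(\pi)\!)$ with $0<|\pi|<1$. Since $\K$ is finite over this field, $R_{ij}$ is a field.

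Let $i,j,l$ be distinct. Taking commutators gives $V_{ij}V_{jl}\subset V_{il}$. For nonzero $\xi\in V_{ij}$ and $\xi'\in V_{ji}$ we get
\[
\xi\xi'V_{il}\subset\xi V_{jl}\subset V_{il}.
\]
Thus $\xi\xi'$ lies in the field $R_{il}$, and both inclusions are equalities. In the same way $V_{li}\xi=V_{lj}$. It follows that all the $V_{ij}$ are scalar multiples of each other, so the $R_{ij}$ are all equal to one field $R$. Since $\xi V_{jl}$ does not depend on $\xi$, each $V_{ij}$ has dimension one over $R$.

Put $c_1=1$ and choose nonzero $c_j\in V_{1j}$ for $j>1$. Then $V_{ij}=c_i^{-1}c_jR$. After conjugating $H$ by $c=\diag(c_1,\dots,c_n)$ we have $V_{ij}=R$ for all $i\neq j$, and so $\SL_n(R)\subset H$.

\emph{Step 4: the second inclusion.} Let $h\in H$ and $Y=hE_{ij}h^{-1}$ with $i\ne j$. By \eqref{eq;transport}, the off-diagonal entries of $Y$ and of its conjugates by all $u_{i'j'}(1)$ lie in $R$. Hence so do the differences of the diagonal entries of $Y$, that is, $Y-\lambda I\in M_n(R)$ for some $\lambda\in\K$. The eigenvalue $-\lambda$ of this matrix has geometric multiplicity $n-1>n/2$, which forces $\lambda\in R$. So $H$ normalizes the $R$-algebra $M_n(R)$, and the Skolem--Noether theorem gives $h=\mu h_0$ with $\mu\in\K^*$ and $h_0\in\GL_n(R)$. Finally $\mu^n=\det h_0^{-1}\in R$, so $h^n\in\SL_n(R)$.
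\end{proof}

\section{Gluing of Bounded Orbits}\label{sec;gluing}

We now turn to Theorem \ref{thm;main}. Fix an irreducible polynomial $f\in\F[t]$ of degree $n$, and let
\[
k_0=\F(f),\qquad \K_0=\F(\!(f^{-1})\!).
\]
The extension $k/k_0$ is separable of degree $n$ and totally ramified at infinity, so $k\otimes_{k_0}\K_0=\K$.

We use two standard facts on central simple algebras over a global field \cite[\S\S28, 32]{Reiner}. Given two places $\fp_1,\fp_2$ of $k_0$, there is a central division algebra of degree $n$ over $k_0$ with invariants $\pm1/n$ at these places which splits at all other places. Any extension of degree $n$ in which $\fp_1$ and $\fp_2$ are inert embeds in this algebra.

\begin{lem}\label{lem;division}
There are a field $L\subset M_n(k)$ as in Lemma \ref{lem;maximal} and $g_0\in\GL_n(\K)$ with the following properties.
\begin{enumerate}
\item There are $n$ distinct $k$-embeddings $\lambda\mapsto\lambda_i$ of $L$ into $\K$ such that $g_0\lambda g_0^{-1}=\diag(\lambda_1,\dots,\lambda_n)$ for all $\lambda\in L$.
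\item For every finitely generated $\F[t]$-module $\Lambda\subset k^n$, the product $\prod_i|(hg_0v)_i|$ has a positive lower bound for $h\in\SL_n(\K_0)$ and $0\ne v\in\Lambda$.
\end{enumerate}
Moreover, $[g_0]$ can be chosen in any given nonempty open subset of $X$.
\end{lem}

\begin{proof}
The place $\fp_1=(f)$ of $k_0$ is inert in $k$. By the Chebotarev density theorem there is a second inert finite place $\fp_2$. Let $B$ be the corresponding division algebra.

By weak approximation and Hensel's lemma, there is a monic polynomial of degree $n$ over $k_0$ which has $n$ distinct roots in $\K_0$, is irreducible modulo $\fp_1$ and $\fp_2$, and has irreducible factors of degrees $1$ and $n-1$ modulo a third prime. Let $L_0$ be the field generated by one root. The Galois group is transitive and contains an $(n-1)$-cycle, so it is primitive. The splitting field lies in $\K_0$, so it is linearly disjoint from $k$ over $k_0$. Hence $L=L_0\otimes_{k_0}k$ is a field of degree $n$ over $k$ with no proper intermediate field.

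Embed $k$ and $L_0$ in $B$. We regard $B$ as a vector space over $k$ by right multiplication and identify it with $k^n$. Left multiplication by $L_0$ then embeds $L$ in $M_n(k)$. Choose an isomorphism $\iota:B\otimes_{k_0}\K_0\to M_n(\K_0)$ which makes $L_0$ diagonal. The space $\K_0^n$ of row vectors is a one-dimensional right vector space over $k\otimes_{k_0}\K_0=\K$. Fix a $\K$-linear isomorphism $\psi:\K_0^n\to\K$ and define $g_0$ by
\[
(g_0v)_i=\psi\big(i\text{th row of }\iota(v)\big).
\]
This is a $\K$-linear bijection from $B\otimes_{k_0}\K_0=\K^n$ to $\K^n$, and it satisfies (1).

For $h\in\SL_n(\K_0)$, the number $(hg_0v)_i$ is the image under $\psi$ of the $i$th row of $h\iota(v)$. The norm $|\psi(\cdot)|$ is equivalent to the maximum norm on $\K_0^n$. So there is $\kappa>0$, depending only on $\psi$, with
\[
\prod_i|(hg_0v)_i|\ge\kappa\,|\det(h\iota(v))|=\kappa\,|\det\iota(v)|.
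\]
For $0\neq v\in B$ the reduced norm $\det\iota(v)$ is a nonzero element of $k_0$. Its values on $\Lambda$ have a common denominator in $\F[f]$, since $\Lambda$ is finitely generated over $\F[f]$. This proves (2).

Both properties persist if $(g_0,L)$ is replaced by $(g_0b,b^{-1}Lb)$ with $b\in\SL_n(k)$. The last assertion follows, since $\SL_n(k)$ is dense in $G$.
\end{proof}

Fix $L$ and $g_0$ as in the lemma. By weak approximation there is $\lambda\in L^*$ such that $\theta=\lambda_1/\lambda_2$ has absolute value $q^{-1}$. For $s,r\in\K$ with $0<|s|,|r|<1$ put
\[
w(s,r)=I+sE_{12}+rE_{21},\qquad x(s,r)=[w(s,r)g_0].
\]
This restriction on $s$ and $r$ is in force for the rest of the section.

\begin{lem}\label{lem;bounded}
If $s\in\K_0$ and $r\in\theta\K_0$, then $Dx(s,r)$ is bounded.
\end{lem}

\begin{proof}
Let $0\ne v\in\F[t]^n$ and $\xi=g_0v$. Apply Lemma \ref{lem;division}(2) to $v$ with $h=u_{12}(s)$, and to $\lambda v\in\lambda\F[t]^n$ with $h=u_{21}(r/\theta)$. We obtain $\kappa>0$, independent of $v$, such that
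\[
|(\xi_1+s\xi_2)\,\xi_2\,\xi_3\cdots\xi_n|\ge\kappa,\qquad
|\xi_1\,(\xi_2+r\xi_1)\,\xi_3\cdots\xi_n|\ge\kappa.
\]
If $|\xi_1|\le|\xi_2|$, then $|\xi_2+r\xi_1|=|\xi_2|$. Otherwise $|\xi_1+s\xi_2|=|\xi_1|$. In both cases
$|(\xi_1+s\xi_2)(\xi_2+r\xi_1)\xi_3\cdots\xi_n|\ge\kappa$, so $\fm(w(s,r)g_0)>0$.
\end{proof}

Let $\cR$ be the set of proper closed subfields of $\K$ that contain a nonconstant polynomial $P\in\F[t]$. The finite extension $\K/\F_p(\!(P^{-1})\!)$ is generated by $t$ and one separable element. It is therefore simple and has finitely many intermediate fields. So $\cR$ is countable.

\begin{lem}\label{lem;exceptional}
If $Dx(s,r)$ is bounded and $sr$ lies in no member of $\cR$, then $x(s,r)\in\cE$.
\end{lem}

\begin{proof}
Write $w=w(s,r)$ and $x=x(s,r)=g\Gamma$, where $g\in G$ is a diagonal matrix times $wg_0$. By Dirichlet's unit theorem for the order $L\cap M_n(\F[t])$, there is $\gamma\in L\cap\Gamma$ whose images under the $n$ embeddings satisfy
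\begin{equation}\label{eq;unit}
|\gamma_1|=\dots=|\gamma_{n-1}|<1<|\gamma_n|.
\end{equation}
No positive power of $\gamma$ lies in $k$. So each of them generates $L$, and $\gamma_1/\gamma_2$ has infinite order.

Let $H$ be a full rank subgroup with $Hx$ closed, and put $a=g_0\gamma g_0^{-1}\in D$. Since $|\gamma_1|=|\gamma_2|$, the matrices $a^{-j}wg_0\gamma^j=a^{-j}wa^jg_0$ are bounded. By Lemma \ref{lem;closing}, $\gamma^N\in\Delta_H$ for some $N\geq1$.

We claim that $\Delta_H\not\subset L$. Since $Dx$ is bounded, Lemma \ref{lem;closing} gives $\delta_j\in\Delta_H$, for infinitely many $j\ge0$, such that $a_1^jg\delta_j$ is bounded. Suppose all $\delta_j$ lie in $L$. Then $b_j=g_0\delta_jg_0^{-1}\in D$, and $a_1^jwb_j$ is bounded. Its diagonal part $a_1^jb_j$ is bounded in $D$. Hence $a_1^jwa_1^{-j}$ is bounded, which is false as $s\ne0$. This proves the claim. By Lemma \ref{lem;maximal}, $\Delta_H$ spans $M_n(k)$. As $H$ was arbitrary, $x$ is irreducible.

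Let $R$ and $c$ be given by Lemma \ref{lem;structure}. Then $b=cg\gamma^{nN}g^{-1}c^{-1}$ lies in $\SL_n(R)$. By \eqref{eq;unit}, its trace is a nonconstant element of $\F[t]$. So $R=\K$ or $R\in\cR$. Put $\rho=sr$ and $\mu_i=\gamma_i^{nN}$. Up to conjugation by a diagonal matrix, the upper left $2\times2$ block of $b$ is
\[
\frac1{1-\rho}\begin{pmatrix}\mu_1-\rho\mu_2&s(\mu_2-\mu_1)\\ r(\mu_1-\mu_2)&\mu_2-\rho\mu_1\end{pmatrix}.
\]
Since $\mu_1\ne\mu_2$, we obtain
\[
\eta:=\frac{\rho}{(1+\rho)^2}=-\frac{b_{12}b_{21}}{(b_{11}-b_{22})^2}\in R.
\]
Now $\rho$ is the fixed point of the contraction $z\mapsto\eta(1+z)^2$ of $\{|z|<1\}$. Iterating from $0$ shows that $\rho\in R$. Therefore $R=\K$ and $H=G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;main}]
Let $R\in\cR$. The closed subgroup $\{\xi\in\K_0:\theta\xi\in R\}$ has Haar measure zero in $\K_0$. Indeed, otherwise it is open, and taking ratios gives $\K_0\subset R$ and then $\theta\in R$. Thus $R$ would contain $\F$ and a uniformizer of $\K$, contrary to $R\ne\K$.

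By Fubini's theorem and Lemmas \ref{lem;bounded} and \ref{lem;exceptional}, we have $d\,x(s,r)\in\cE$ for all $d\in D$ and almost all $(s,r)\in\K_0\times\theta\K_0$. The map $(d,s,r)\mapsto d\,x(s,r)$ is bi-Lipschitz near $(I,0,0)$, because the parameters can be read off from the entries of $d\,w(s,r)$. Its values there are close to $[g_0]$. A ball of small radius $\varepsilon$ has Haar measure comparable to $\varepsilon^{n-1}$ in $D$ and to $\varepsilon^{1/n}$ in $\K_0$. The mass distribution principle and the last assertion of Lemma \ref{lem;division} give the dimension bound.

Let $x=x(s,r)$ satisfy the hypotheses of Lemma \ref{lem;exceptional}, and let $\gamma$ and $a$ be as in its proof. With $\chi=\gamma_1/\gamma_2$ we have $a^jx=x(\chi^js,\chi^{-j}r)$. The closure $U$ of $\chi^{\Z}$ is an infinite compact group, so it is uncountable. For $\zeta\in U$, the point $x(\zeta s,\zeta^{-1}r)$ lies in $\overline{Dx}$, and hence in $\cE$ by Lemma \ref{lem;exceptional}. The cosets $Dw(\zeta s,\zeta^{-1}r)$ are distinct and $\Gamma$ is countable. So these points lie on uncountably many $D$-orbits.
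\end{proof}

\section{Explicit Orbits in Characteristic Two}\label{sec;two}

It remains to prove Theorem \ref{thm;two}. From now on $p=2$, $n=3$ and $\bb=\diag(1,\beta,\beta^2)$. We index the rows of $M=(m_{ij})$ by $1,2,3$ and its columns by $0,1,2$ modulo $3$.

Define $\F$-linear operators $T_1,T_2,T_3$ on $\F[y,y^{-1}]$ by $T_iy^j=m_{ij}y^j$. They commute with multiplication by $y^3$ and with the substitution $y\mapsto y^{-2}$. For an interval $J\subset\Z$, let $\cP(J)$ be the span of the $y^j$ with $j\in J$. For $\nu\in\Z_{\ge0}^3$ put $\|\nu\|=\nu_1+\nu_2+\nu_3$ and
\[
W(\nu)=\{F:\ord T_iF\ge\nu_i\text{ for }i=1,2,3\},
\]
where $\ord$ is the order of vanishing at $y=1$.

\begin{lem}\label{lem;pade}
If $\#J=\|\nu\|$, then $\cP(J)\cap W(\nu)=0$.
\end{lem}

\begin{proof}
We use induction on $\|\nu\|$. If all $\nu_i\le1$, the assertion is the nonvanishing of a minor of $M$. Otherwise let $\nu^-=\lfloor\nu/2\rfloor$ and $\nu^+=\lceil\nu/2\rceil$, rounded coordinatewise. Then $\|\nu^\pm\|=(\|\nu\|\pm o)/2<\|\nu\|$, where $o$ is the number of odd coordinates of $\nu$.

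Let $F\in\cP(J)\cap W(\nu)$. After multiplying by $y^3$ if necessary, we may assume $\min J=-2j$ with $j\in\Z$. Write
\[
F=A(y^{-2})+y^3B(y^{-2}),\qquad A\in\cP(J_A),\quad B\in\cP(J_B).
\]
Here $J_A$ is the interval of $\lceil\|\nu\|/2\rceil$ integers ending at $j$, and $J_B$ is the interval of $\lfloor\|\nu\|/2\rfloor$ integers ending at $j+1$. We have
\[
T_iF=\big(T_i(A+B)\big)(y^{-2})+(y^3+1)\,(T_iB)(y^{-2}).
\]
In characteristic $2$ the substitution doubles $\ord$, and $\ord(y^3+1)=1$. So the two terms, when nonzero, have orders of different parity. It follows that $A+B\in W(\nu^+)$ and $B\in W(\nu^-)$.

If $o\le1$, then $\#J_B=\|\nu^-\|$ and $\#J_A=\|\nu^+\|$. By induction $B=0$, and then $A=0$. If $o\ge2$, then $J_A\cup J_B$ and $J_A\cap J_B$ are intervals with $\|\nu^+\|$ and $\|\nu^-\|$ elements. By induction $A=B$, and then $B=0$.
\end{proof}

For $l\geq 0$ there is a bijection between polynomials $F=\sum_{j=0}^2y^jP_j(y^3)$ in $\cP([0,3l+2])$ and vectors $v=(v_0,v_1,v_2)\in\F[t]^3$ of degree at most $l$. It is given by $v_j=t^lP_j((t+1)/t)$. We have $(g_Mv)_i=t^l(T_iF)(\beta)$, and $|\beta-1|=q^{-1}$. Hence
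\begin{equation}\label{eq;dictionary}
|(g_Mv)_i|=q^{\,l-\ord T_iF}.
\end{equation}

In the next two lemmas $\F'\subset\F$ is a subfield with $2^e$ elements, where $\gcd(e,6)=1$.

\begin{lem}\label{lem;recurrence}
Suppose $M$ has entries in $\F'$. For every $z\in\overline{D[g_M]}$ there is $M'\in\GL_3(\F')$ such that $[M'\bb]\in\overline{Dz}$.
\end{lem}

\begin{proof}
Let $\cO=\F'[\![t^{-1}]\!]$, and let $D_0\subset D$ consist of the matrices whose diagonal entries are powers of $t$. Write $d\in D_0$ as $\diag(t^{\nu_i-l})$ with $\nu_i\ge0$ and $\|\nu\|=3l$. For $j=0,1,2$, counting dimensions gives a nonzero $F_j\in\cP([j,j+3l])\cap W(\nu)$ with coefficients in $\F'$. By Lemma \ref{lem;pade}, its coefficient of $y^j$ is nonzero.

Let $\gamma=(\gamma_{ij})_{0\le i,j\le2}$ be the matrix whose columns correspond to $F_0,F_1,F_2$. The ranges of the exponents show that
\begin{equation}\label{eq;level}
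t+1\mid\gamma_{ij}\ \text{ for }i<j,\qquad t\mid\gamma_{ij}\ \text{ for }i>j.
\end{equation}
At $t=1$ the matrix $\gamma$ is triangular with nonzero diagonal, so $\det\gamma\ne0$. By \eqref{eq;dictionary}, $dg_M\gamma$ has entries in $\cO$. Thus $\det\gamma$ is constant, and we rescale $F_0$ to make it $1$. Then
\[
u=dM\,\bb\gamma\bb^{-1}\in\GL_3(\cO).
\]

Let $Q=q^{2m}$ with $m\geq 1$, so that $Q\equiv1\pmod3$. Denote by $u^{(Q)}$ the matrix obtained by raising the entries of $u$ to the power $Q$. Then $u^{(Q)}=d^QM\,\bb\gamma'\bb^{-1}$, where
\[
\gamma'_{ij}=\gamma_{ij}^Q\Big(\frac{t+1}{t}\Big)^{(i-j)(Q-1)/3}.
\]
By \eqref{eq;level} we have $\gamma'\in\Gamma$. So $d^Q[g_M]$ lies in the compact set
\[
Y_m=\{[u^{(Q)}\bb]:u\in\GL_3(\cO)\}.
\]
The group $\{d^Q:d\in D_0\}$ is cocompact in $D$. Hence $\overline{D[g_M]}\subset C_mY_m$ for a compact set $C_m\subset D$, and $Dz$ meets $Y_m$ for every $m$. Since $u^{(Q)}$ is congruent modulo $t^{-Q}$ to an element of the finite group $\GL_3(\F')$, the lemma follows on letting $m\to\infty$.
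\end{proof}

\begin{lem}\label{lem;nocompact}
Let $M'\in\GL_3(\F')$. No full rank subgroup has a compact orbit through $x=[M'\bb]$.
\end{lem}

\begin{proof}
Suppose there is one. Then $Dx$ is bounded, so all entries of $M'$ are nonzero. Write $x=g\Gamma$, where $g\in G$ is a diagonal matrix times $M'\bb$.

We first show that $x$ is irreducible. Embed the cubic field $L=k(\beta)$ in $M_3(k)$ using the basis $1,\beta,\beta^2$. The element
\[
\epsilon=t(\beta+1)^3=1+t\beta+t\beta^2
\]
has norm $1$ and $|\epsilon|=q^{-2}$. The entries of its matrix are polynomials over $\F_2$ of degree at most $1$. Let $S_i$ be the diagonal matrix formed from the $i$th row of $M'$, and let $\gamma_i=S_i^{-1}\epsilon S_i\in\Gamma$. The $i$th row of $g$ is a left eigenvector of $\gamma_i$ with eigenvalue $\epsilon$, and the entries of $\gamma_i^j$ have absolute value at most $q^j$. So $\{a_i^jg\gamma_i^j\}_{j\ge0}$ is bounded. If $H$ has full rank and $Hx$ is closed, Lemma \ref{lem;closing} shows that $\Delta_H$ contains positive powers of $\gamma_1$ and $\gamma_2$.

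Every positive power of $\gamma_i$ generates the field $S_i^{-1}LS_i$. Suppose these fields agree for $i=1,2$. Then $S_1S_2^{-1}=\diag(r_0,r_1,r_2)$ conjugates the matrix of $\beta$ to an element of $L$ with the same zero entries, hence to a multiple of $\beta$. So $r_1/r_0=r_2/r_1=r_0/r_2$ is a cube root of unity in $\F'$. It equals $1$ because $e$ is odd. Thus two rows of $M'$ are proportional, which is impossible. By Lemma \ref{lem;maximal}, any two positive powers of $\gamma_1$ and $\gamma_2$ generate $M_3(k)$. So $x$ is irreducible.

Now let $Hx$ be compact, and take $R$ and $c$ from Lemma \ref{lem;structure}. Put $k'=\F'(t)$, $k''=k'\cap R$ and
\[
B=\{b\in M_3(k'):cg\,b\,(cg)^{-1}\in M_3(R)\}.
\]
This is a $k''$-algebra whose elements have traces in $k''$. It contains $\gamma_1^N$ and $\gamma_2^N$ for some $N\geq1$, so it contains a $k'$-basis of $M_3(k')$. The trace form is nondegenerate, so the coordinates of elements of $B$ in this basis lie in $k''$. Therefore $B\otimes_{k''}k'=M_3(k')$.

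Suppose that $0\neq b\in B$ is singular, and choose $0\ne v\in\F[t]^3$ in its image. The vector $cgv$ is annihilated by a nonzero row vector over $R$. Some element of $\SL_3(R)$ thus moves it to a vector with a zero coordinate, and diagonal elements of $\SL_3(R)$ then move it arbitrarily close to $0$. This contradicts the compactness of $Hx$. So $B$ is a central division algebra of degree $3$ over $k''$ which is split by $k'$.

The degree of a division algebra divides the degree of each of its finite splitting fields. We obtain a contradiction by showing that $[k':k'']$ is finite and prime to $3$. Let $\delta\in\F_2[t]\cap R$ be the discriminant of the characteristic polynomial of $\gamma_1^N$. The other two conjugates of $\epsilon$ are $\epsilon_\pm=t(\omega^{\pm1}\beta+1)^3$, where $\omega$ is a primitive cube root of unity. We have $|\epsilon_\pm|=q$, and $\epsilon_+-\epsilon_-=t\beta(\beta+1)$ has absolute value $1$. If $2^j$ is the largest power of $2$ dividing $N$, it follows that
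\[
|\epsilon_+^N-\epsilon_-^N|=q^{N-2^j},\qquad |\epsilon_\pm^N-\epsilon^N|=q^N.
\]
So $\deg\delta=6N-2^{j+1}$ is positive and prime to $3$. Since $[k':k'']$ divides $[k':\F_2(\delta)]=e\deg\delta$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;two}]
By Lemma \ref{lem;pade}, every nonzero $F\in\cP([0,3l+2])$ satisfies $\sum_i\ord T_iF\le3l+2$. Since $|\det g_M|=1$, equation \eqref{eq;dictionary} gives $\fm(g_M)\ge q^{-2}$. The opposite inequality holds for every matrix, so (1) follows.

For (2), suppose that $z\in\overline{D[g_M]}$, that $H$ has full rank and that $Hz$ is compact. Then $DHz$ is compact, so it contains $\overline{Dz}$. By Lemma \ref{lem;recurrence}, there are $M'\in\GL_3(\F')$ and $d\in D$ with $[M'\bb]\in dHz$. This set is a compact orbit of the full rank subgroup $dHd^{-1}$, contrary to Lemma \ref{lem;nocompact}.
\end{proof}

\end{document}
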